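\documentclass[reqno,centertags,11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Sac}{\Sigma_{\mathrm{ac}}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]

\begin{document}
\title[Jacobi matrices with independent entries]{Jacobi Matrices with Independent Entries and their Absolutely Continuous Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a Jacobi matrix whose parameters $(a_n,b_n)$ are independent, uniformly bounded random vectors, with $a_n$ bounded away from zero, we determine the essential support of the absolutely continuous spectrum. If the variances of the parameters have a finite sum, it is almost surely that of the matrix of mean values. If the sum is infinite, it is almost surely empty. The means and the distributions are otherwise arbitrary. The first statement settles the random version of the Kiselev--Last--Simon conjecture, which Breuer and Last had obtained under a growth hypothesis on the transfer matrices.

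We show that coefficient stripping increases the hyperbolic mean oscillation of the $m$-function by at most a factor of $4$. This implies that the transfer matrices are bounded in every $L^p$, $p<\infty$, on nearly all of the absolutely continuous spectrum. The same results hold for independent Verblunsky coefficients.
\end{abstract}
\maketitle

\section{Introduction}

Fix $M>1$ and put $\cP=[1/M,M]\times[-M,M]$. A sequence $c_n=(a_n,b_n)\in\cP$, $n\ge1$, defines a Jacobi matrix on $\ell^2(\mathbb N)$,
\begin{equation}
(Jy)_n=a_{n-1}y_{n-1}+b_ny_n+a_ny_{n+1},\qquad y_0=0 .
\end{equation}
Let $\mu$ be the spectral measure of $\delta_1$, and let $m(z)=\int (t-z)^{-1}d\mu(t)$ for $z$ in the upper half-plane $\C_+$. For real $x$ we write $m(x)=\lim_{\eta\downarrow0}m(x+i\eta)$. The essential support of the absolutely continuous spectrum is
\begin{equation}
\Sac(J)=\{x\in\R:\ m(x)\text{ exists and lies in }\C_+\}.
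\end{equation}
Equalities between such sets are understood up to sets of Lebesgue measure zero, and $|\cdot|$ applied to a set denotes Lebesgue measure.

The orthonormal polynomials $p_n$ and the second kind polynomials $q_n$ make up the transfer matrix. With $T_0=1$,
\begin{gather}
A(c,z)=\frac1a\begin{pmatrix}z-b&1\\-a^2&0\end{pmatrix},\qquad c=(a,b),\\
T_n(z)=A(c_n,z)\cdots A(c_1,z)=\begin{pmatrix}p_n(z)&q_n(z)\\-a_np_{n-1}(z)&-a_nq_{n-1}(z)\end{pmatrix}.
\end{gather}
We shall need the Wronskian identity and the confluent Christoffel--Darboux formula:
\begin{align}
a_n(q_np_{n-1}-p_nq_{n-1})&=1,\label{wr}\\
a_n(p_n'p_{n-1}-p_np_{n-1}')(x)&=K_{n-1}(x,x):=\sum_{j=0}^{n-1}p_j(x)^2 .\label{cd}
\end{align}
\medskip

Trace class perturbations do not change $\Sac(J)$. For the free matrix, neither do square summable ones \cite{DK,KS}. Kiselev, Last and Simon \cite{KLS03} conjectured that square summable perturbations preserve the absolutely continuous spectrum over every background. For the free background the special role of $\ell^2$ was known earlier from random potentials \cite{DSS,KU,KLS98}. Breuer and Last \cite{BL} took up the \emph{random version} of the conjecture, in which the background is arbitrary and the perturbation has independent centered entries with summable variances. For diagonal perturbations they proved the following.

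\begin{theorem}[Breuer--Last]\label{thmBL}
Let $W_n$ be independent real random variables of mean zero. Almost surely, $\Sac(J+W)$ contains almost every $x\in\Sac(J)$ for which $\sum_n\E(W_n^2)\|T_n(x)\|^4<\infty$.
\end{theorem}

This covers the energies at which $T_n(x)$ is bounded. Avila \cite{Av} showed, however, that the transfer matrices can be unbounded at almost every point of $\Sac(J)$. For a general $J$, the theory of Last and Simon \cite{LS} controls their second power rather than the fourth:

\begin{theorem}[Last--Simon]\label{thmLS}
Up to a null set, $\Sac(J)$ is the set of real $x$ with
\begin{equation}\label{ls}
\liminf_{N\to\infty}\frac1N\sum_{n=1}^N\|T_n(x)\|^2<\infty .
\end{equation}
\end{theorem}

In \cite{LS} this is stated for $a_n=1$, and the proof is the same for parameters in $\cP$. One inclusion comes from Fatou's lemma. For the other, \eqref{wr} and \eqref{ls} exclude subordinate solutions, and \cite{KP} applies.
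\medskip

In Theorem \ref{thmLp} we obtain control of all powers of the transfer matrix. Theorem \ref{thmconv} then proves the random version of the conjecture, and Theorem \ref{thmdiv} proves its converse. Together they say that for independent parameters, almost surely,
\begin{equation}\label{dich}
\Sac(J)=\begin{cases}\Sac(\E J)&\text{if }\sum_n(\operatorname{Var}a_n+\operatorname{Var}b_n)<\infty,\\ \emptyset&\text{otherwise.}\end{cases}
\end{equation}
We make no claim about individual deterministic perturbations.

Lemma \ref{leminter} below is the classical real-line analogue of a theorem of Wong \cite{Wong}, found independently by Simon \cite{Sim07}.

\begin{theorem}[Wong]\label{thmW}
Let $h_n$ be a paraorthogonal polynomial on the unit circle. Let $s_n$ be the polynomial of the second kind, obtained by reversing the signs of the Verblunsky coefficients and of the boundary parameter. Then the zeros of $h_n$ and $s_n$ strictly interlace.
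\end{theorem}

Our argument runs as follows. On the line, interlacing for all values of the boundary parameter implies that $T_n$ carries a \emph{constant} to a function whose extension to $\C_+$ is antiholomorphic. On the other hand, $T_n$ carries $m$ to a holomorphic function $m_n$. So wherever $m$ is almost constant, $m_n$ is almost both holomorphic and antiholomorphic. Hence it is almost constant too, uniformly in $n$.

Background on orthogonal polynomials can be found in \cite{OPUC,Rice}, and on the function theory we use in \cite{Gar}.

\section{Properties of transfer matrices}\label{secprop}

Matrices act on the Riemann sphere as M\"obius maps. The pseudohyperbolic and hyperbolic metrics on $\C_+$ are
\begin{equation}
\rho(\zeta,\zeta')=\left|\frac{\zeta-\zeta'}{\zeta-\ol{\zeta'}}\right|,\qquad d=\log\frac{1+\rho}{1-\rho}.
\end{equation}
Thus $\rho\le1/2$ means $d\le\log3$. The same formula gives $\rho(t,\zeta)=1$ for real $t$. The Cayley map $\chi(\zeta)=(\zeta-i)/(\zeta+i)$ transports $\rho$ to $|u-v|/|1-\bar vu|$ on the unit disk $\D$.
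\medskip

\emph{1. Isometries.}\quad For real $x$ we have $A(c,x)\in SL_2(\R)$. Every $T\in SL_2(\R)$ preserves $\rho$ and $d$, and satisfies
\begin{equation}
\|T^{-1}\|=\|T\|\ge1,\qquad \log\|T\|^2=d(Ti,i).
\end{equation}

\emph{2. Stripping.}\quad Let $m_n:\C_+\to\C_+$ be the $m$-function of $J$ with its first $n$ rows and columns removed, so $m_0=m$. It depends only on $c_{n+1},c_{n+2},\dots$. The relation $1/m_{n-1}=b_n-z-a_n^2m_n$ says that
\begin{equation}
m_n(z)=A(c_n,z)\,m_{n-1}(z)=T_n(z)\,m(z),
\end{equation}
and this passes to boundary values. In particular, $x\in\Sac(J)$ if and only if $m_n(x)$ exists and lies in $\C_+$. For such $x$, Property 1 and the triangle inequality give
\begin{equation}\label{normdist}
\bigl|\log\|T_n(x)\|^2-d(m_n(x),i)\bigr|\le d(m(x),i).
\end{equation}

\emph{3. Compactness.}\quad For fixed $z\in\C_+$ the points $m_n(z)$, $n\ge0$, lie in a compact subset of $\C_+$. Indeed $\|J\|\le3M$, so $|m_n(z)|\le1/\im z$ and $\im m_n(z)\ge\im z/(|z|+3M)^2$. Also, $\Sac(J)$ lies in a bounded interval which does not depend on $J$.
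\medskip

\emph{4. Dependence on the parameters.}\quad The set $\cP$ is compact and convex, and $A(c,x)^{\pm1}$ is smooth in $c$ near $\cP$. For each compact $\mathcal K\subset\C_+$ there is $\gamma>0$ such that
\begin{equation}\label{nondeg}
\rho\bigl(A(c,x)^{-1}\zeta,\ A(c',x)^{-1}\zeta\bigr)\ge\gamma|c-c'|
\end{equation}
for all $c,c'\in\cP$, $x\in\R$ and $\zeta\in\mathcal K$. To check this, note that $A(c,x)^{-1}\zeta=-1/(x-b+a^2\zeta)$. The left side therefore equals
\[
\frac{|(a^2-a'^2)\zeta-(b-b')|}{|a^2\zeta-a'^2\bar\zeta-(b-b')|}.
\]
The denominator is bounded. The numerator is at least a constant times $|a^2-a'^2|+|b-b'|$, because $\zeta$ is bounded and stays away from $\R$.

\section{Paraorthogonal polynomials of the first and second kind}\label{secpop}

On the real line, the counterparts of Wong's polynomials are
\begin{equation}
h_n(z,t)=p_n(z)+ta_np_{n-1}(z),\qquad s_n(z,t)=q_n(z)+ta_nq_{n-1}(z),
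\end{equation}
where $n\ge1$ and $t\in\R$. They are related to the transfer matrix by
\begin{equation}\label{pull}
T_n(z)^{-1}t=-\frac{s_n(z,t)}{h_n(z,t)} .
\end{equation}
The zeros of $h_n$ are the eigenvalues of the $n\times n$ corner of $J$ with $b_n$ replaced by $b_n-ta_n^2$. So there are $n$ of them, all real and simple. The degree of $s_n$ is $n-1$.

The two lemmas of this section are classical on the line. We prove the first by Wong's method: at a zero of $h_n$, the Christoffel--Darboux kernel gives $h_n'$ and the Wronskian gives $s_n$.

\begin{lemma}\label{leminter}
The zeros of $h_n$ and $s_n$ strictly interlace. More precisely,
\begin{equation}\label{pf}
-\frac{s_n(z,t)}{h_n(z,t)}=\sum_{\xi:\ h_n(\xi,t)=0}\ \frac{1}{K_{n-1}(\xi,\xi)}\,\frac1{\xi-z}.
\end{equation}
\end{lemma}

\begin{proof}
At a zero $\xi$ we have $p_n(\xi)=-ta_np_{n-1}(\xi)$. Substituting this in \eqref{cd} and \eqref{wr} gives
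\[
a_np_{n-1}(\xi)\,h_n'(\xi,t)=K_{n-1}(\xi,\xi),\qquad a_np_{n-1}(\xi)\,s_n(\xi,t)=1 .
\]
Hence $s_n/h_n$ has residue $1/K_{n-1}(\xi,\xi)>0$ at $\xi$. This proves \eqref{pf}, and the interlacing follows from the signs of the residues.
\end{proof}

\begin{lemma}\label{lemanti}
For $\zeta\in\C_+$ and $n\ge0$, the function $w\mapsto T_n(\bar w)\zeta$ is an antiholomorphic map of $\C_+$ into $\C_+$. It extends continuously to $\R$.
\end{lemma}

\begin{proof}
Let $n\ge1$ and $\im z<0$. If $T_n(z)\zeta=t\in\R$, then \eqref{pull} and \eqref{pf} give $\im\zeta<0$, which is false. If $T_n(z)\zeta=\infty$, then $\zeta=-q_{n-1}(z)/p_{n-1}(z)$. This is $0$ when $n=1$ and has negative imaginary part by \eqref{pf} when $n\ge2$, so this case is impossible too. For real $z$ we have $T_n(z)\zeta\in\C_+$. As the closed lower half-plane is connected, $T_n(z)\zeta\in\C_+$ throughout it. The remaining claims hold because $T_n(z)\zeta$ is rational in $z$.
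\end{proof}

\section{Results}

The first two results are deterministic. Let $P_z(x)=\im z/(\pi|x-z|^2)$ be the Poisson kernel. For a holomorphic $F:\C_+\to\C_+$, define the \emph{hyperbolic mean oscillation}
\begin{equation}
\osc(F,z)=\int_\R\rho\bigl(F(x),F(z)\bigr)^2P_z(x)\,dx .
\end{equation}

\begin{lemma}\label{mainlemma}
For every $n\ge0$ and $z\in\C_+$,
\begin{equation}
\osc(m_n,z)\le4\osc(m,z).
\end{equation}
\end{lemma}

The lemma is related to Khrushchev's proof of Rakhmanov's theorem through Schur iterates \cite{Kh} and to the value distribution theorem of Breimesser and Pearson \cite{BP}. For measures in the Szeg\H o class, Bessonov and Denisov \cite{BD} bound the Poisson mean oscillation of the Schur iterates by a local entropy. Lemma \ref{mainlemma} has no hypothesis on the measure.

\begin{theorem}\label{thmLp}
For every $\delta>0$ there is a set $S\subset\Sac(J)$ with $|\Sac(J)\setminus S|<\delta$ such that
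\begin{equation}\label{Lp}
\sup_{n\ge0}\int_S\|T_n(x)\|^p\,dx<\infty\qquad\text{for all }0<p<\infty .
\end{equation}
\end{theorem}

The case $p=2$ goes back to \cite{LS}. The statement for $p=\infty$ is false by \cite{Av}. On the unit circle, $L^p$ bounds with $p>2$ have been proved under global conditions on the weight, such as the Muckenhoupt condition; see \cite{AAD}.
\medskip

Now let $c_1,c_2,\dots$ be independent random vectors with values in $\cP$. The two coordinates of $c_n$ may depend on each other. Let $\bar J$ be the Jacobi matrix with parameters $\bar c_n=\E c_n$, and put
\begin{equation}
\sigma_n^2=\E|c_n-\bar c_n|^2=\operatorname{Var}a_n+\operatorname{Var}b_n .
\end{equation}

\begin{theorem}\label{thmconv}
If $\sum_n\sigma_n^2<\infty$, then $\Sac(J)=\Sac(\bar J)$ almost surely.
\end{theorem}

\begin{corollary}\label{cor}
Let $J_0$ be any bounded Jacobi matrix. Let $W_n$ be independent real random variables, not necessarily bounded, with $\E W_n=0$ and $\sum_n\E W_n^2<\infty$. Then $\Sac(J_0+W)=\Sac(J_0)$ almost surely.
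\end{corollary}

Compared with Theorem \ref{thmBL}, the growth hypothesis is gone, and the perturbation is also shown to create no new absolutely continuous spectrum.

\begin{theorem}\label{thmdiv}
If $\sum_n\sigma_n^2=\infty$, then almost surely $J$ has no absolutely continuous spectrum.
\end{theorem}

Earlier results in this direction include \cite{DSS,KU,KLS98}, for the free background and decaying variances, and \cite{GK}, for general backgrounds and variances bounded below. Under their stronger hypotheses those papers also identify the type of the singular spectrum, which we do not.

Theorems \ref{thmconv} and \ref{thmdiv} give \eqref{dich}. For example, take any $J$ with absolutely continuous spectrum, a bounded real sequence $\lambda_n$, and independent fair signs. The perturbation $b_n\mapsto b_n\pm\lambda_n$ almost surely preserves all of $\Sac(J)$ if $\lambda\in\ell^2$, and almost surely destroys all of it otherwise.
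\medskip

Finally, for a measure on the unit circle let $\Sac$ be the set where the density of its absolutely continuous part is positive.

\begin{theorem}\label{thmcirc}
Let the Verblunsky coefficients $\alpha_0,\alpha_1,\dots$ of $\mu$ be independent, with $|\alpha_n|\le r<1$. If $\sum_n\E|\alpha_n-\E\alpha_n|^2<\infty$, then almost surely $\Sac(\mu)=\Sac(\bar\mu)$, where $\bar\mu$ has coefficients $\E\alpha_n$. Otherwise $\mu$ is almost surely singular.
\end{theorem}

For decaying coefficients with rotation invariant distributions, see \cite[Section 12.7]{OPUC}.

\section{Proof of Lemma \ref{mainlemma}}

\begin{proof}
Fix $n$ and $z$, and put $\zeta=m(z)$. The M\"obius map
\[
\phi(u)=\frac{u-m_n(z)}{u-\ol{m_n(z)}}
\]
sends $\C_+$ onto $\D$. For $w\in\C_+$ define
\begin{equation}
f(w)=\phi(m_n(w)),\qquad g(w)=\phi\bigl(T_n(\bar w)\zeta\bigr).
\end{equation}
The function $f$ is bounded and holomorphic, and $f(z)=0$. By Lemma \ref{lemanti}, $\bar g$ is also bounded and holomorphic. Therefore
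\[
\int_\R f(x)\ol{g(x)}P_z(x)\,dx=f(z)\ol{g(z)}=0 .
\]
This orthogonality gives
\begin{equation}\label{orth}
\osc(m_n,z)=\int_\R|f|^2P_z\,dx\le\int_\R|f-g|^2P_z\,dx .
\end{equation}
For almost every real $x$ we have $m_n(x)=T_n(x)m(x)$, and $T_n(x)$ preserves $\rho$. Hence
\[
|f(x)-g(x)|\le2\left|\frac{f(x)-g(x)}{1-\ol{g(x)}f(x)}\right|
=2\rho\bigl(T_n(x)m(x),T_n(x)\zeta\bigr)=2\rho\bigl(m(x),m(z)\bigr).
\]
This includes the points where $m(x)$ is real, since there $|f(x)|=1$ and $\rho=1$. Inserting the bound in \eqref{orth} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thmLp}}

We need two lemmas. The first makes $\osc(m,z)$ small near typical points of $\Sac(J)$. The second turns small oscillation into one step of an iteration.

\begin{lemma}\label{lemleb}
For almost every $x\in\Sac(J)$, as $z\to x$ nontangentially, $m(z)\to m(x)$ and $\osc(m,z)\to0$.
\end{lemma}

\begin{proof}
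Let $u=\chi\circ m$, a bounded holomorphic function. Let $x\in\Sac(J)$ be a Lebesgue point of its boundary function. As $z\to x$ nontangentially,
\[
\int_\R|u(y)-u(x)|P_z(y)\,dy\to0,
\]
and in particular $u(z)\to u(x)\in\D$. It remains to note that
\[
\rho(m(y),m(z))^2\le\rho(m(y),m(z))\le\frac{|u(y)-u(z)|}{1-|u(z)|}.\qedhere
\]
\end{proof}

For a dyadic interval $I$ with center $x_I$, put $z_I=x_I+i|I|$. Given a holomorphic $F:\C_+\to\C_+$, the \emph{stopping intervals} of $I$ are the maximal dyadic intervals $I'\subset I$ with $\rho(F(z_{I'}),F(z_I))>1/2$.

\begin{lemma}\label{lemstop}
There is an absolute constant $C_0$ such that the stopping intervals of $I$ have total length at most $C_0\osc(F,z_I)|I|$. Each of them satisfies
\begin{equation}\label{step}
d\bigl(F(z_{I'}),F(z_I)\bigr)\le2\log3 .
\end{equation}
\end{lemma}

\begin{proof}
The function
\[
G(w)=\frac{F(w)-F(z_I)}{F(w)-\ol{F(z_I)}}\cdot\frac{|I|}{w-\ol{z_I}}
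\]
belongs to $H^2(\C_+)$, and $\|G\|_2^2=\pi|I|\osc(F,z_I)$. If $I'$ is a stopping interval, then $|z_{I'}-\ol{z_I}|\le3|I|$, so $|G(z_{I'})|>1/6$. Consequently the nontangential maximal function
\[
G^*(x)=\sup\{|G(w)|:\ |\re w-x|\le\im w\}
\]
exceeds $1/6$ on $I'$. The stopping intervals are disjoint, and $\|G^*\|_2\le C\|G\|_2$ by the Hardy--Littlewood maximal theorem. Chebyshev's inequality gives the first claim.

Let $I''\subset I$ be the dyadic parent of $I'$. By maximality, $\rho(F(z_{I''}),F(z_I))\le1/2$. By the Schwarz--Pick lemma,
\[
\rho(F(z_{I'}),F(z_{I''}))\le\rho(z_{I'},z_{I''})=\sqrt{5/37}<1/2 .
\]
The triangle inequality for $d$ gives \eqref{step}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmLp}]
Fix an integer $p\ge1$ and define $\varepsilon$ by $4C_0\varepsilon=9^{-p}/2$. For $k\ge1$, let $S_k$ be the set of $x\in\Sac(J)$ at which the conclusion of Lemma \ref{lemleb} holds, $d(m(x),i)\le k$, and
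\[
\osc(m,z_I)\le\varepsilon\quad\text{for every dyadic }I\ni x\text{ with }|I|\le2^{-k}.
\]
By Lemma \ref{lemleb}, the sets $S_k$ increase to $\Sac(J)$, up to a null set. They do not depend on $n$.

Fix $k$, $n$, and a dyadic interval $I_0$ of length $2^{-k}$ which meets $S_k$. We form stopping intervals with respect to $F=m_n$. Let $\cG_0=\{I_0\}$, and let $\cG_{j+1}$ consist of those stopping intervals of members of $\cG_j$ which meet $S_k$.

Every $I\in\cG_j$ meets $S_k$, so $\osc(m_n,z_I)\le4\varepsilon$ by Lemma \ref{mainlemma}. Lemma \ref{lemstop} and induction give
\begin{equation}\label{gen}
\sum_{I\in\cG_j}|I|\le2^{-j}9^{-pj}|I_0|,\qquad
d\bigl(m_n(z_I),m_n(z_{I_0})\bigr)\le2j\log3\quad(I\in\cG_j).
\end{equation}
So for almost every $x\in S_k\cap I_0$ there is a last $j$ such that $x$ lies in some $I\in\cG_j$. This $x$ lies in no stopping interval of $I$. Hence $\rho(m_n(z_{I'}),m_n(z_I))\le1/2$ for every dyadic $I'$ with $x\in I'\subset I$. As $I'$ shrinks, $z_{I'}\to x$ nontangentially, and $m_n(z_{I'})=T_n(z_{I'})m(z_{I'})\to m_n(x)$. Therefore
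\[
D(x):=d\bigl(m_n(x),m_n(z_{I_0})\bigr)\le(2j+1)\log3 .
\]
Summing over the possible values of $j$ and using \eqref{gen},
\begin{equation}
\int_{S_k\cap I_0}e^{pD(x)}dx\le\sum_{j\ge0}3^{(2j+1)p}\,2^{-j}9^{-pj}|I_0|=2\cdot3^p|I_0| .
\end{equation}
By \eqref{normdist},
\[
\log\|T_n(x)\|^2\le k+D(x)+d(m_n(z_{I_0}),i)\qquad(x\in S_k\cap I_0).
\]
By Property 3, the last term is bounded in $n$, and only finitely many intervals $I_0$ meet $S_k$. Thus $\sup_n\int_{S_k}\|T_n\|^{2p}dx<\infty$.

For each integer $p\ge1$, choose $k$ so large that the corresponding $S_k$ omits less than $2^{-p}\delta$ of the measure of $\Sac(J)$. The intersection of these sets is the required $S$.
\end{proof}

\section{Proof of Theorem \ref{thmconv}}

Let $\cF_n$ be the $\sigma$-algebra generated by $c_1,\dots,c_n$, and let $\bar T_n$ be the transfer matrices of $\bar J$. The next lemma is the martingale estimate underlying Theorem \ref{thmBL}. We put it in a form that is symmetric in $J$ and $\bar J$.

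\begin{lemma}\label{lemmart}
Fix $x\in\R$. With probability one, if at least one of the series
\begin{equation}\label{series}
\sum_{n\ge1}\sigma_n^2\|\bar T_{n-1}(x)\|^4,\qquad\sum_{n\ge1}\sigma_n^2\|T_{n-1}(x)\|^4
\end{equation}
converges, then $\|T_n(x)\|/\|\bar T_n(x)\|$ is bounded above and away from zero.
\end{lemma}

\begin{proof}
Write $A_n=A(c_n,x)$, $\bar A_n=A(\bar c_n,x)$ and $\Gamma_n=\bar T_n^{-1}T_n\in SL_2(\R)$. Then
\begin{alignat*}{2}
\Gamma_n&=(1+X_n)\Gamma_{n-1},&\qquad X_n&=\bar T_{n-1}^{-1}(\bar A_n^{-1}A_n-1)\bar T_{n-1},\\
\Gamma_n^{-1}&=(1+X_n')\Gamma_{n-1}^{-1},& X_n'&=T_{n-1}^{-1}(A_n^{-1}\bar A_n-1)T_{n-1}.
\end{alignat*}
Let $Z$ be either $\bar A_n^{-1}A_n-1$ or $A_n^{-1}\bar A_n-1$. It is a smooth function of $c_n$ which vanishes at $\bar c_n$, and it is independent of $\cF_{n-1}$. Taylor's formula gives $\|\E Z\|\le C\sigma_n^2$ and $\E\|Z\|^2\le C\sigma_n^2$, with $C$ independent of $n$.

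In the Hilbert--Schmidt norm $\|\cdot\|_2$ we have
\[
\|(1+X)\Gamma\|_2^2=\|\Gamma\|_2^2+2\operatorname{tr}(\Gamma^{t}X\Gamma)+\|X\Gamma\|_2^2 .
\]
Since $T_{n-1}$ and $\Gamma_{n-1}$ are $\cF_{n-1}$-measurable, Property 1 gives
\begin{align*}
\E\bigl(\|\Gamma_n\|_2^2\mid\cF_{n-1}\bigr)&\le\bigl(1+3C\sigma_n^2\|\bar T_{n-1}\|^4\bigr)\|\Gamma_{n-1}\|_2^2,\\
\E\bigl(\|\Gamma_n^{-1}\|_2^2\mid\cF_{n-1}\bigr)&\le\bigl(1+3C\sigma_n^2\|T_{n-1}\|^4\bigr)\|\Gamma_{n-1}^{-1}\|_2^2 .
\end{align*}
Hence
\[
\frac{\|\Gamma_n\|_2^2}{\prod_{k=1}^n(1+3C\sigma_k^2\|\bar T_{k-1}\|^4)}
\quad\text{and}\quad
\frac{\|\Gamma_n^{-1}\|_2^2}{\prod_{k=1}^n(1+3C\sigma_k^2\|T_{k-1}\|^4)}
\]
are nonnegative supermartingales, so both are almost surely bounded. If one of the series \eqref{series} converges, it follows that $\|\Gamma_n\|=\|\Gamma_n^{-1}\|$ is bounded. The lemma follows from $T_n=\bar T_n\Gamma_n$.
\end{proof}

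\begin{proof}[Proof of Theorem \ref{thmconv}]
By Fubini's theorem, for almost every realization the conclusion of Lemma \ref{lemmart} holds at almost every $x$. Fix such a realization, and apply Theorem \ref{thmLp} with $p=4$ to $\bar J$ and to $J$.

Since $\sum\sigma_n^2<\infty$, the first series in \eqref{series} is integrable over the sets $S$ provided for $\bar J$. So it converges almost everywhere on $\Sac(\bar J)$. In the same way, the second converges almost everywhere on $\Sac(J)$. Thus at almost every point of $\Sac(J)\cup\Sac(\bar J)$, condition \eqref{ls} holds for $J$ if and only if it holds for $\bar J$. Theorem \ref{thmLS} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $W_n'=W_n\mathbf 1_{\{|W_n|\le1\}}$. By the Borel--Cantelli lemma, $W-W'$ almost surely has finite rank. If $\inf a_n=0$, neither $J_0$ nor $J_0+W$ has absolutely continuous spectrum \cite{Dom}. Otherwise Theorem \ref{thmconv} applies to $J_0+W'$. Moreover,
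\[
|\E W_n'|=\bigl|\E\,W_n\mathbf 1_{\{|W_n|>1\}}\bigr|\le\E W_n^2,
\]
so $\E W'$ is trace class. By the Kato--Rosenblum theorem and Theorem \ref{thmconv}, almost surely
\[
\Sac(J_0+W)=\Sac(J_0+W')=\Sac(J_0+\E W')=\Sac(J_0).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thmdiv}}

We show that the spread of the random point $m_n(x)$ decreases with $n$, typically by an amount comparable to $\sigma_n^2$. For a random point $Y\in\C_+$, put
\begin{equation}
V(Y)=\inf_{\zeta\in\C_+}\E\,\rho(Y,\zeta)^2 .
\end{equation}

\begin{lemma}\label{lemvar}
The infimum $V=V(Y)$ is attained at some point $\zeta_*$, and for all $\zeta\in\C_+$,
\begin{equation}\label{var}
\E\,\rho(Y,\zeta)^2\ge V+(1-6V)\,\rho(\zeta,\zeta_*)^2 .
\end{equation}
\end{lemma}

\begin{proof}
The function $\E\rho(Y,\zeta)^2$ is continuous and less than $1$, and it tends to $1$ as $\zeta$ leaves every compact set. So it has a minimum. Map $\C_+$ onto $\D$ so that $\zeta_*$ goes to $0$. In these coordinates $V=\E|Y|^2$ and
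\[
1-\rho(Y,\zeta)^2=\frac{(1-|Y|^2)(1-|\zeta|^2)}{|1-\bar\zeta Y|^2}.
\]
For $|w|<1$ we have $|1-w|\le2$, and so
\[
\left|\frac1{|1-w|^2}-1-2\re w\right|=\left|2\re\frac{w^2}{1-w}+\frac{|w|^2}{|1-w|^2}\right|\le\frac{5|w|^2}{|1-w|^2}.
\]
Take $w=\bar\zeta Y$, multiply by $(1-|Y|^2)(1-|\zeta|^2)$, and take expectations. With $\beta=\E\bigl((1-|Y|^2)Y\bigr)$, this gives
\[
\Bigl|1-\E\rho(Y,\zeta)^2-(1-|\zeta|^2)\bigl(1-V+2\re(\bar\zeta\beta)\bigr)\Bigr|\le5V|\zeta|^2 .
\]
Since $\zeta=0$ is a minimum point, $\beta=0$. The last inequality then yields \eqref{var}.
\end{proof}

\begin{lemma}\label{lemdec}
Fix $x$ such that $x\in\Sac(J)$ almost surely. Let $V_n=V(m_n(x))$, attained at $\zeta_n$. Then $V_n\to0$. Whenever $n\ge1$ and $V_n\le1/12$,
\begin{equation}\label{dec}
V_{n-1}-V_n\ge\tfrac18\,\E\,\rho\bigl(A(c_n,x)^{-1}\zeta_n,\ A(c_n',x)^{-1}\zeta_n\bigr)^2,
\end{equation}
where $c_n'$ is an independent copy of $c_n$.
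\end{lemma}

\begin{proof}
We omit $x$ from the notation. Let $Y_n=\chi^{-1}\bigl(\E(\chi(m)\mid\cF_n)\bigr)$. By martingale convergence, $Y_n\to m$ almost surely. The point $T_nY_n$ is $\cF_n$-measurable, whereas $m_n$ is independent of $\cF_n$. Conditioning on $\cF_n$, we get
\[
V_n\le\E\rho(m_n,T_nY_n)^2=\E\rho(m,Y_n)^2\to0 .
\]

Next suppose $V_n\le1/12$, and let $\zeta\in\C_+$. Since $m_n$ is independent of $c_n$, we may condition on $c_n$ and use Lemma \ref{lemvar}:
\begin{align*}
\E\rho(m_{n-1},\zeta)^2=\E\rho\bigl(m_n,A(c_n)\zeta\bigr)^2
&\ge V_n+\tfrac12\E\rho\bigl(A(c_n)\zeta,\zeta_n\bigr)^2\\
&=V_n+\tfrac12\E\rho\bigl(\zeta,A(c_n)^{-1}\zeta_n\bigr)^2 .
\end{align*}
If $U$ and $U'$ have the same distribution, the triangle inequality gives $\E\rho(U,U')^2\le4\E\rho(\zeta,U)^2$. Apply this with $U=A(c_n)^{-1}\zeta_n$ and $U'=A(c_n')^{-1}\zeta_n$, and take the infimum over $\zeta$.
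\end{proof}

\begin{proof}[Proof of Theorem \ref{thmdiv}]
The functions $m_n(x)$, and the set on which they are defined, are jointly measurable in $x$ and the realization. For fixed $x$, Property 2 shows that $\{x\in\Sac(J)\}$ is a tail event, so its probability is $0$ or $1$. Let $\Sigma$ be the bounded set of those $x$ for which it is $1$. By Fubini's theorem, $\Sac(J)=\Sigma$ almost surely. We assume $|\Sigma|>0$ and prove that $\sum\sigma_n^2<\infty$.

By Theorem \ref{thmLp} and \eqref{normdist}, almost surely
\[
\lim_{R\to\infty}\ \sup_n\bigl|\{x\in\Sigma:\ d(m_n(x),i)>R\}\bigr|=0 .
\]
By dominated convergence we can fix $R$ so that, for every $n$,
\[
\int_\Sigma\Prob\bigl(d(m_n(x),i)>R\bigr)\,dx\le|\Sigma|/8 .
\]
Hence the sets
\[
B_n=\bigl\{x\in\Sigma:\ \Prob\bigl(d(m_n(x),i)>R\bigr)\le1/2\bigr\}
\]
satisfy $|\Sigma\setminus B_n|\le|\Sigma|/4$.

Fix $x\in\Sigma$. For all large $n$ we have $V_n\le1/12$, and then $V_{n-1}\ge V_n$ and
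\[
\Prob\bigl(\rho(m_n(x),\zeta_n)>1/2\bigr)\le4V_n\le1/3 .
\]
If in addition $x\in B_n$, then with positive probability $m_n(x)$ is both within $d$-distance $\log3$ of $\zeta_n$ and within $d$-distance $R$ of $i$. So $\zeta_n$ lies in the compact set $\mathcal K=\{\zeta: d(\zeta,i)\le R+\log3\}$. Now \eqref{dec} and \eqref{nondeg} give
\[
V_{n-1}-V_n\ge\tfrac18\gamma^2\,\E|c_n-c_n'|^2=\tfrac14\gamma^2\sigma_n^2 .
\]
The left sides telescope, so
\begin{equation}
\Lambda(x):=\sum_n\sigma_n^2\,\mathbf 1_{B_n}(x)<\infty\qquad\text{for every }x\in\Sigma .
\end{equation}

Choose $L$ such that $\Sigma'=\{x\in\Sigma:\Lambda(x)\le L\}$ has measure at least $|\Sigma|/2$. Then $|\Sigma'\cap B_n|\ge|\Sigma|/4$ for every $n$, and
\[
\frac{|\Sigma|}4\sum_n\sigma_n^2\le\int_{\Sigma'}\Lambda(x)\,dx\le L|\Sigma| .
\]
Thus $\sum\sigma_n^2\le4L<\infty$.
\end{proof}

\section{Proof of Theorem \ref{thmcirc}}

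\begin{proof}
The proofs of Lemma \ref{mainlemma} and Theorems \ref{thmLp}--\ref{thmdiv} use only Properties 1--4, Lemma \ref{lemanti} and Theorem \ref{thmLS}. We verify these on the circle.

Let $f_n$ be the Schur iterates of $\mu$. They satisfy \cite[Chapters 1 and 3]{OPUC}
\[
f_n(0)=\alpha_n,\qquad f_{n+1}(z)=\frac1z\,\frac{f_n(z)-\alpha_n}{1-\ol{\alpha_n}f_n(z)},
\]
and $f_n$ depends only on $\alpha_n,\alpha_{n+1},\dots$. The density of $\mu$ is $(1-|f_0|^2)/|1-zf_0|^2$, so $\Sac(\mu)=\{|f_0|<1\}$.

Write $z=e^{i\theta}$ and use $\theta$ as the spectral parameter, restricting $\Sac$ to $[0,2\pi)$. Put $c_n=\alpha_{n-1}$, $\cP=\{|\alpha|\le r\}$ and
\[
B(\alpha,\theta)=\frac1{\sqrt{1-|\alpha|^2}}
\begin{pmatrix}e^{-i\theta/2}&0\\0&e^{i\theta/2}\end{pmatrix}
\begin{pmatrix}1&-\alpha\\-\bar\alpha&1\end{pmatrix},\qquad
\Psi=\frac1{\sqrt2}\begin{pmatrix}1&-i\\1&i\end{pmatrix}.
\]
The unitary matrix $\Psi$ acts as $\chi$. Define
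\[
A(\alpha,\theta)=\Psi^{-1}B(\alpha,\theta)\Psi,\qquad m_n(\theta)=\chi^{-1}\bigl(f_n(e^{i\theta})\bigr)\quad(\theta\in\C_+).
\]
For real $\theta$ we have $B\in SU(1,1)$, so $A\in SL_2(\R)$. This is Property 1. Property 2 is the recursion for $f_n$. Property 3 follows from the Schwarz lemma, which gives $|f_n(z)|\le(r+|z|)/(1+r|z|)$.

For Property 4, only \eqref{nondeg} needs proof. Let $\theta$ be real, $\zeta\in\D$ and $w=e^{i\theta}\zeta$. Then
\[
u:=B(\alpha,\theta)^{-1}\zeta=\frac{\alpha+w}{1+\bar\alpha w}.
\]
If $u'$ corresponds to $\alpha'$ in the same way, then
\[
(\alpha-\alpha')-\ol{(\alpha-\alpha')}\,wu=(u-u')(1+\ol{\alpha'}w).
\]
Hence $(1-|\zeta|)|\alpha-\alpha'|\le2|u-u'|\le4\rho(u,u')$, which gives \eqref{nondeg}.

On the circle, Lemma \ref{lemanti} is the consequence of Theorem \ref{thmW} that corresponds to Section \ref{secpop}. It can also be checked one factor at a time: for $\im\theta\ge0$, the map
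\[
B(\alpha,\bar\theta)\zeta=e^{-i\bar\theta}\,\frac{\zeta-\alpha}{1-\bar\alpha\zeta}
\]
sends $\D$ into $\D$, is holomorphic in $\zeta$, and is antiholomorphic in $\theta$.

Finally, for real $\theta$ the product $B(\alpha_{n-1},\theta)\cdots B(\alpha_0,\theta)$ is unitarily conjugate to a unimodular multiple of the Szeg\H o transfer matrix, so the two have the same norm. Theorem \ref{thmLS} for the Szeg\H o transfer matrices is proved in \cite[Section 10.9]{OPUC}.
\end{proof}

\section{Acknowledgements}

Besides the works discussed above, this paper borrows three techniques. The iteration in the proof of Theorem \ref{thmLp} is the stopping time argument of John and Nirenberg \cite{JN}. The moment estimate in Lemma \ref{lemmart} follows \cite{KLS98,BL}. Lemma \ref{lemvar} is a bounded substitute for the variance inequality for barycenters in nonpositive curvature \cite{St}.

\end{document}
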